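\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\R}{\boldsymbol{R}}
\newcommand{\C}{\boldsymbol{C}}
\newcommand{\Schw}{\mathcal{S}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\tr}{\operatorname{tr}}

\title[Analytic hypoellipticity without M\'etivier's condition]
{Analytic hypoellipticity without M\'etivier's condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A stratified group of step two is called a M\'etivier group if every nonzero functional on its second layer induces a symplectic form on the first one. Rothschild conjectured that no other non-Abelian stratified group carries an analytic hypoelliptic homogeneous left-invariant differential operator. Let $G$ be the product of the three-dimensional Heisenberg group and the real line. We construct such an operator on $G$, scalar and of order $16$, and so disprove the conjecture. As a corollary we obtain a transversally elliptic operator which is analytic hypoelliptic although its characteristic manifold is foliated by Treves curves.
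\end{abstract}

\maketitle

\section*{Introduction}

In \cite{glowacki} G{\l}owacki proves that the inverse of an invertible convolution operator on a homogeneous group is as smooth as the operator itself. He confines the central frequency to a fixed shell and turns invertibility into decay of the inverse kernel by commuting with the coordinate functions. The dilations carry the estimates to all other shells. No derivatives in the central frequency are estimated at that stage; they are recovered afterwards from the equation. Here we consider a related question of real analyticity.

A differential operator $P$ is \emph{analytic hypoelliptic} if every distribution $u$ is real analytic on every open set on which $Pu$ is. Let $P$ be left-invariant and homogeneous of positive degree on a stratified group. If the group is Abelian, then $P$ is analytic hypoelliptic exactly when it is hypoelliptic. M\'etivier \cite{metivier} proved the same for the groups that now bear his name; see also Treves \cite{treves} and Tartakoff \cite{tartakoff}. On the remaining groups the expected answer has been the opposite one. A conjecture of Rothschild \cite{rothschild} (see also \cite{blu}, Section 5.10) asserts that \emph{on a stratified group which is neither Abelian nor M\'etivier no such $P$ is analytic hypoelliptic}.

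The evidence starts with Baouendi and Goulaouic \cite{bg}, whose example lifts to the sublaplacian on the product $G$ of the Heisenberg group and the line. Helffer \cite{helffer} showed that analytic hypoellipticity fails if $P$ is not injective in suitable nonunitary representations. This is a nonlinear eigenvalue problem. Eigenvalues have been found for many operators by Pham The Lai--Robert \cite{pr}, Christ \cite{christ}, Chanillo--Helffer--Laptev \cite{chl}, Helffer--Robert--Wang \cite{hrw} and Aboud--Robert \cite{ar}. Pencils without eigenvalues are known (see \cite{ar}, Section 2), but the symbols of those examples have real zeros.

We show that the conjecture is false, already on $G$. The proof has two parts. The first resembles the scheme of \cite{glowacki}. We sum the commutators with the coordinates into conjugations by exponentials. If all the conjugated operators are invertible, the inverse kernel at a fixed central frequency has Gaussian decay, and dilations and Euler's equation then give analyticity. Invertibility on $L^2$ does not imply invertibility of the conjugates, so this has to be arranged.

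The second part arranges it. In the Bargmann model our operator is a product of four ordinary differential operators of order two which are solved by Airy functions. Their monodromy does not depend on the parameters and has no fixed vector, which excludes eigenvalues. Each factor has poles, but the poles cancel in the product.

Let us mention two further debts. The factors are closely related to the linear problem for the algebraic solution of the degenerate third Painlev\'e equation, whose reduction to a classical equation is known, see Ohyama--Okumura \cite{oo}. The bookkeeping of poles by conditions of the form $f'(w_0)=cf(w_0)$ comes from the description of ideals of the Weyl algebra by Cannings--Holland \cite{ch}. No result of these two papers is needed below.

\section{Representations}

Let $G=\R^3\times\R$ with the multiplication
$$
(x,t)(x',t')=\big(x+x',\,t+t'+\tfrac12(x_1x_2'-x_2x_1')\big)
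$$
and the dilations $(x,t)\mapsto(rx,r^2t)$. The algebra $\U$ of left-invariant differential operators is generated by
$$
D_1=-i(\partial_1-\tfrac12x_2\partial_t),\qquad
D_2=-i(\partial_2+\tfrac12x_1\partial_t),\qquad
D_3=-i\partial_3,
$$
which have degree one. We have $[D_1,D_2]=-iD_t$, where $D_t=-i\partial_t$. Since $D_3$ is central, $G$ is not a M\'etivier group.

Let $P\in\U$ be homogeneous of degree $d$. Replacing $D_j$ by $\xi_j$ and $D_t$ by $0$ we get a homogeneous polynomial $\sigma_P$ on $\R^3$. We call it \emph{elliptic} if it vanishes only at the origin. In that case $P$ has order $d$, and its principal symbol at $(x,t;\xi,\tau)$ is
\begin{equation}\label{principal}
\sigma_P\big(\xi_1-\tfrac12x_2\tau,\ \xi_2+\tfrac12x_1\tau,\ \xi_3\big).
\end{equation}

For $\lambda=\pm1$ let $\pi_\lambda$ be the Schr\"odinger representation on $L^2(\R)$ with $d\pi_\lambda(D_t)=\lambda$ and $d\pi_\lambda(D_3)=0$. We take $\pi_{-1}=\overline{\pi_1}$. For $\omega\in\C^3$ let
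$$
\pi_{\lambda,\omega}(x,t)=e^{i\omega\cdot x}\pi_\lambda(x,t),
\qquad
P_\lambda(\omega)=d\pi_{\lambda,\omega}(P).
$$
If $\omega$ is real, then $\pi_{\lambda,\omega}$ is unitarily equivalent to $\pi_{\lambda,\omega_3e_3}$. Up to dilations, these are all the infinite-dimensional irreducible unitary representations of $G$.

We have $e^{-i\omega\cdot x}Pe^{i\omega\cdot x}=\sum_{|\alpha|\le d}\omega^\alpha P_\alpha$. Here $P_\alpha\in\U$ is a multiple of an iterated commutator of $P$ with the coordinates $x_j$ and is homogeneous of degree $d-|\alpha|$. Thus
\begin{equation}\label{taylor}
P_\lambda(\omega+\omega')=\sum_{|\alpha|\le d}\omega^\alpha(P_\alpha)_\lambda(\omega').
\end{equation}

The harmonic oscillator $H=d\pi_\lambda(D_1^2+D_2^2)$ has the simple eigenvalues $1,3,5,\dots$. For $\zeta\in\R$ let $\Lambda_\zeta=(H+\zeta^2)^{1/2}$. The operators $d\pi_\lambda(D_1\pm iD_2)$ are weighted shifts in the Hermite basis. Hence, for every $D\in\U$ homogeneous of degree $l$,
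\begin{equation}\label{bounded}
\sup_{\zeta\in\R}\|D_\lambda(\zeta e_3)\Lambda_\zeta^{-l}\|<\infty.
\end{equation}

If $\sigma_P$ is elliptic, then $P_\lambda(\omega)$ is globally elliptic of order $d$. It is therefore a Fredholm operator from the domain of $H^{d/2}$ to $L^2(\R)$. Its kernel lies in $\Schw(\R)$, and the orthogonal complement of its range is the kernel of its formal adjoint in $\Schw(\R)$; see Shubin \cite{shubin}, Chapter IV.

We say that $P$ is \emph{admissible} if $\sigma_P$ is elliptic and $P_\lambda(\omega)$ is invertible for $\lambda=\pm1$ and all $\omega\in\C^3$. The transpose $P^t$ and the formal adjoint $P^*$ of an admissible operator are admissible. Indeed, $(P^t)_\lambda(\omega)$ is the transpose of $P_{-\lambda}(-\omega)$, and $(P^*)_\lambda(\omega)$ is the formal adjoint of $P_\lambda(\bar\omega)$.

An admissible operator satisfies the Rockland condition. By Helffer--Nourrigat \cite{hn}, for every $D\in\U$ homogeneous of degree $d$ we then have $\|d\pi(D)\psi\|\le C\|d\pi(P)\psi\|$ on smooth vectors, with one constant for all irreducible unitary representations $\pi$. For even $d$ we take $D=(D_1^2+D_2^2+D_3^2)^{d/2}$ and get
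\begin{equation}\label{maximal}
\|\Lambda_\zeta^d\psi\|\le C\|P_\lambda(\zeta e_3)\psi\|,
\qquad \psi\in\Schw(\R),\ \zeta\in\R.
\end{equation}

We shall also use analytic elliptic regularity in the following form.

\begin{lemma}\label{elliptic}
Let $R_1,R_2$ be differential operators of positive orders with analytic coefficients. Suppose that their principal symbols have no common nonzero real root over a given point. If $R_1u$ and $R_2u$ are analytic near that point, then so is $u$.
\end{lemma}

\begin{proof}
If $m_j$ is the order of $R_j$, then $(R_1^*R_1)^{m_2}+(R_2^*R_2)^{m_1}$ is elliptic near the point and takes $u$ to an analytic function.
\end{proof}

\section{Main step}

We first reduce the problem to invertibility.

\begin{proposition}\label{criterion}
Every admissible operator $P$ of even degree $d\ge4$ is analytic hypoelliptic.
\end{proposition}

We keep such a $P$ fixed in this section and write $\|\cdot\|_1$ for the trace norm. The next lemma rests on a classical determinant argument.

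\begin{lemma}\label{resolvent}
For $\lambda=\pm1$, $\omega\in\C^3$ and $\zeta\in\R$,
$$
\|P_\lambda(\omega+\zeta e_3)^{-1}\|_1\le e^{C(1+|\omega|^2)}(1+|\zeta|)^{2-d}.
$$
\end{lemma}

\begin{proof}
All constants below are independent of $\zeta$. By (\ref{maximal}), the operator $T=P_\lambda(\zeta e_3)\Lambda_\zeta^{-d}$ satisfies $\|T^{-1}\|\le C$. By (\ref{taylor}) and (\ref{bounded}),
$$
P_\lambda(\omega+\zeta e_3)\Lambda_\zeta^{-d}=T(I+B(\omega)),
\qquad
B(\omega)=\sum_{l=1}^dB_l(\omega)\Lambda_\zeta^{-l},
$$
where $B_l$ is a polynomial and $\|B_l(\omega)\|\le C|\omega|^l$. By hypothesis, $I+B(\omega)$ is invertible. Since $\|\Lambda_\zeta^{-d}\|_1\le C(1+|\zeta|)^{2-d}$, it is enough to show that $\|(I+B(\omega))^{-1}\|\le e^{Cr^2}$ whenever $r\ge1$ and $|\omega|\le r$.

Let $\Pi_j$ be the projection onto the first $j$ Hermite functions. For $|\omega|\le2r$ and $j\ge0$,
\begin{equation}\label{tail}
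\|B(\omega)(I-\Pi_j)\|\le C\sum_{l=1}^d\Big(\frac{r^2}{j+1}\Big)^{l/2}.
\end{equation}
Choose an integer $N$ with $r^2\le N\le Cr^2$ such that the right-hand side is at most $1/2$ for $j=N$. Then
$$
I+B=\big(I+B(I-\Pi_N)\big)(I+J),
\qquad
J=\big(I+B(I-\Pi_N)\big)^{-1}B\Pi_N.
$$
The operator $J(\omega)$ is holomorphic for $|\omega|<2r$ and has rank at most $N$. By (\ref{tail}) its singular values satisfy $1+s_j(J)\le C(N/j)^{d/2}$ for $1\le j\le N$. Therefore
$$
\prod_j\big(1+s_j(J)\big)\le C^N(N^N/N!)^{d/2}\le e^{C_1N}.
$$
The function $\Delta=\det(I+J)$ is holomorphic and has no zeros. Moreover, $\Delta(0)=1$ and $|\Delta|\le e^{C_1N}$. Harnack's inequality, applied to $C_1N-\log|\Delta|$ on complex lines through the origin, gives $|\Delta(\omega)|\ge e^{-2C_1N}$ for $|\omega|\le r$. We conclude by the inequality
$$
\|(I+J)^{-1}\|\le|\det(I+J)|^{-1}\prod_j\big(1+s_j(J)\big),
$$
see Gohberg--Krein \cite{gk}, Chapter V, Theorem 5.1.
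\end{proof}

\begin{lemma}\label{gauss}
For $\lambda=\pm1$ there is a continuous function $k_\lambda$ on $\R^3$ such that, for some $c>0$,
$$
P\big(e^{i\lambda t}k_\lambda(x)\big)=e^{i\lambda t}\delta_0(x),
\qquad
|k_\lambda(x)|\le Ce^{-c|x|^2}.
$$
\end{lemma}

\begin{proof}
Let
$$
k_\lambda(x)=\frac1{4\pi^2}\int_{\R}
\tr\Big(\pi_{\lambda,\omega+\zeta e_3}(x,0)\,P_\lambda(\omega+\zeta e_3)^{-1}\Big)\,d\zeta.
$$
By Lemma \ref{resolvent} the integral is continuous in $x$ and entire in $\omega$. It does not depend on real $\omega$, by unitary equivalence and a translation in $\zeta$. Hence it does not depend on $\omega$ at all. The choice $\omega=i\varepsilon x$ gives
$$
|k_\lambda(x)|\le C\exp\big(-\varepsilon|x|^2+C\varepsilon^2|x|^2\big),
$$
which is the required bound if $\varepsilon>0$ is small.

Now take $\omega=0$ and $\varphi\in C_c^\infty(G)$. We use the identity $\pi(P^t\varphi)=\pi(\varphi)\,d\pi(P)$, then the character formula for $\pi_\lambda$ and Fourier inversion in $x_3$. This gives
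$$
\int_Ge^{i\lambda t}k_\lambda(x)P^t\varphi\,dx\,dt
=\frac1{4\pi^2}\int_{\R}\tr\pi_{\lambda,\zeta e_3}(\varphi)\,d\zeta
=\int_{\R}e^{i\lambda t}\varphi(0,t)\,dt.
$$
\end{proof}

\begin{lemma}\label{kernel}
There is a distribution $K$ on $G$, real analytic away from the origin, such that $PK=D_t^d\delta_0$.
\end{lemma}

\begin{proof}
For real $\lambda\ne0$ put $k_\lambda(x)=|\lambda|^{(3-d)/2}k_{\operatorname{sgn}\lambda}(|\lambda|^{1/2}x)$. By homogeneity, the equation of Lemma \ref{gauss} holds for all $\lambda\ne0$. The integral
$$
K(x,t)=\frac1{2\pi}\int_{\R}\lambda^de^{i\lambda t}k_\lambda(x)\,d\lambda
$$
converges in the sense of tempered distributions, and $PK=D_t^d\delta_0$.

Let $x\ne0$. By the Gaussian bound, the integral converges locally uniformly when $t$ is replaced by $t+is$ with $|s|<c|x|^2$. The resulting function of $(x,t,s)$ is annihilated by $P$ and by $\partial_t+i\partial_s$. By (\ref{principal}) and Lemma \ref{elliptic} it is analytic.

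It remains to consider the points $(0,t)$ with $t\ne0$. The distribution $K$ is homogeneous of degree $-d-5$, so
$$
(x\cdot\partial_x+2t\partial_t+d+5)K=0.
$$
Over $(0,t)$ the principal symbol of this operator vanishes only for $\tau=0$, and that of $P$ only for $\xi=0$. Lemma \ref{elliptic} applies again.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
Let $Pu$ be analytic near $g_0\in G$. The planes $x_3=\mathrm{const}$ are noncharacteristic. By the Cauchy--Kovalevskaya theorem we may subtract an analytic function from $u$ and assume that $Pu=0$ near $g_0$. Let $\chi$ be a cutoff function equal to $1$ near $g_0$. Then $v=P(\chi u)$ has compact support and vanishes near $g_0$.

Let $K$ be the distribution of Lemma \ref{kernel} for $P^t$. For a test function $\varphi$ we have $P^t(\varphi\star K)=D_t^d\varphi$, and so $\langle D_t^d(\chi u),\varphi\rangle=\langle v,\varphi\star K\rangle$. Thus, near $g_0$,
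$$
D_t^du(g)=\langle v,K(g^{-1}\,\cdot\,)\rangle,
$$
which is an analytic function of $g$. Now apply Lemma \ref{elliptic} to $P$ and $D_t^d$.
\end{proof}

\section{The operators $E$ and $F$}

Consider the algebra of finite sums $\sum r_jy^j$, where $r_j\in\C(z,\zeta)[h]$, with the commutation rule $[y,r]=h\,\partial r/\partial z$. We give $z,y,\zeta$ degree one and $h$ degree two. Let
$$
n=\zeta+z,\qquad p=\zeta-2z,\qquad Q_\pm=z^2y+\zeta^3\pm\tfrac16hz,
$$
and
\begin{equation}\label{EF}
\begin{split}
E&=z^{-2}\big(Q_-\,n^{-1}Q_+-\zeta^3np\big),\\
F&=z^{-2}\big(Q_+\,(np)^{-1}Q_--\zeta^3n\big).
\end{split}
\end{equation}
These elements are homogeneous of degrees $3$ and $2$.

The poles at $z=0$ cancel. In fact, $n^2p=\zeta^3-3\zeta z^2-2z^3$, whence $Q_\mp Q_\pm-\zeta^3n^2p=z^2S_\pm$ with
$$
S_\pm=yz^2y+2\zeta^3(y+z)+3\zeta^4+\tfrac{\pm6-1}{36}h^2.
$$
Consequently,
\begin{equation}\label{EFreg}
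E=\frac1n\,S_+-\frac h{n^2}\,Q_+,
\qquad
F=\frac1{np}\,S_--\frac{h(p-2n)}{n^2p^2}\,Q_-.
\end{equation}
For $h=0$ the algebra is commutative, and then
\begin{equation}\label{sigma}
E=\frac\sigma n,\qquad F=\frac\sigma{np},\qquad
\sigma=z^2y^2+2\zeta^3(y+z)+3\zeta^4.
\end{equation}

In the next two lemmas $\zeta$ and $h\ne0$ are complex numbers, and $y=h\,d/dz+c$ with an arbitrary $c\in\C$. Thus $E$ and $F$ are ordinary differential operators of order two with rational coefficients.

\begin{lemma}\label{monodromy}
The operators $E$, $F$ and their formal transposes are injective on meromorphic functions on $\C$.
\end{lemma}

\begin{proof}
Conjugating by an exponential we may assume that $c=0$. Let first $\zeta\ne0$. Put $\eta=pz^{-2/3}$, so that $d\eta/dz=-\frac23nz^{-5/3}$. For a solution $U$ of the Airy equation
$$
U''(\eta)=\frac{9\zeta^3}{4h^2}\,\eta\,U(\eta)
$$
define
$$
u=e^{\zeta^3/(hz)}z^{-1/6}U(\eta),
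\qquad
v=-\tfrac23h\,e^{\zeta^3/(hz)}z^{1/6}U'(\eta).
$$
Since $Q_\pm$ annihilates $e^{\zeta^3/(hz)}z^{\mp1/6}$, we find that
$$
Q_+u=nv,\qquad Q_-v=\zeta^3np\,u.
$$
Hence $Eu=0$ and $Fv=0$. Both $U\mapsto u$ and $U\mapsto v$ are injective, so we obtain all the solutions in this way.

The Airy equation has a basis of solutions $\phi_0(\eta^3)$, $\eta\phi_1(\eta^3)$ with entire $\phi_0,\phi_1$, and $\eta^3$ is a single-valued function of $z$. It follows that for both $E$ and $F$ the monodromy around $z=0$ has the eigenvalues $e^{\pm i\pi/3}$.

The same holds for $\zeta=0$. In this case $E$ annihilates $z^{1/6}$ and $z^{-1/6}$, while $F$ annihilates $z^{1/6}$ and $z^{5/6}$.

A transposed equation has the contragredient monodromy. So in no case is $1$ an eigenvalue, whereas a nonzero meromorphic solution would be a fixed vector.
\end{proof}

\begin{lemma}\label{local}
Let $\zeta\ne0$, let $l$ be one of the functions $n,p$, and let $z_0$ be its zero. Let $Q$ be one of the operators $Q_\pm$. If $g,g_0$ are holomorphic near $z_0$, then so is
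$$
f=z^{-2}l^2\big(Q(g/l)+g_0\big),
$$
and $Qf(z_0)=0$.
\end{lemma}

\begin{proof}
Note that $z_0\ne0$, that $l'$ is constant, and that $[Q,l]=hz^2l'$. Therefore
$$
f=z^{-2}l\,Qg-hl'g+z^{-2}l^2g_0.
$$
Applying $Q$ to the three terms and evaluating at $z_0$, we get $hl'Qg(z_0)$, $-hl'Qg(z_0)$ and $0$.
\end{proof}

\section{The operator $P$}

We return to the group and change the generators of $\U$ to
$$
a=D_1+iD_2,\qquad a^*=D_1-iD_2,\qquad\zeta=D_3,\qquad\mu=2D_t.
$$
Then $[a^*,a]=\mu$. We embed $\U$ in the algebra of finite sums $\sum r_j(a^*)^j$, where $r_j\in\C(a,\zeta)[\mu]$ and $[a^*,r]=\mu\,\partial r/\partial a$. The elements of $\U$ are the sums with polynomial coefficients.

Fix the numbers
$$
\kappa=\frac{2+5i}{20},\qquad b=\frac{7i}{10},
$$
and let
\begin{equation}\label{copies}
\begin{aligned}
z_1&=\tfrac12\zeta+a,\quad&y_1&=-4\zeta-\kappa^{-1}(a^*-b\zeta),\quad&h_1&=-\kappa^{-1}\mu,\\
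z_2&=\tfrac12\zeta-a,&y_2&=-4\zeta+\bar\kappa^{-1}(a^*-b\zeta),&h_2&=-\bar\kappa^{-1}\mu.
\end{aligned}
\end{equation}
We have $[y_j,z_j]=h_j$. So each object of the previous section has two copies, which we mark by the index $j$. Note that $p_1=-p_2=-2a$. Our operator is
\begin{equation}\label{P}
P=E_2\,n_2^2\,F_2\,p_1^2\,F_1\,n_1^2\,E_1.
\end{equation}

\begin{proposition}\label{polynomial}
The element $P$ belongs to $\U$ and is homogeneous of degree $16$. Moreover, $\sigma_P=-\sigma_1^2\sigma_2^2$.
\end{proposition}

\begin{proof}
The degree is $3+2+2+2+2+2+3=16$, and the value at $\mu=0$ follows from (\ref{sigma}). We have to show that the coefficients of $P$ are polynomials.

By (\ref{EFreg}) their denominators are products of the linear forms $n_1$, $a$, $n_2$. It is therefore enough to show that they have no poles in $a$ when $\zeta$ and $\mu$ are given nonzero numerical values. Fix such values. Let $a$ act as multiplication by a complex variable $w$, and $a^*$ as $\mu\,d/dw+b\zeta$. Then $y_j=h_j\,d/dz_j-4\zeta$. A differential operator that preserves entire functions has entire coefficients, so it suffices to prove that $Pf$ is entire for every entire $f$.

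The zeros of $n_1,z_1,w,z_2,n_2$ are distinct. By (\ref{EFreg}), no factor of $P$ has a pole at the zero of $z_1$ or of $z_2$. At the other three points we use (\ref{EF}) and follow the factors from right to left.

First, let
$$
f_1=n_1^2E_1f=z_1^{-2}n_1^2\big(Q_{1,-}(g/n_1)-\zeta^3n_1p_1f\big),
\qquad g=Q_{1,+}f.
$$
By Lemma \ref{local}, both $f_1$ and $g_1=n_1^{-1}Q_{1,-}f_1$ are entire.

Next, let
$$
f_2=p_1^2F_1f_1=z_1^{-2}p_1^2\big(Q_{1,+}(g_1/p_1)-\zeta^3n_1f_1\big).
$$
By Lemma \ref{local}, $f_2$ is entire and $Q_{1,+}f_2$ vanishes at $w=0$. At that point $z_1=z_2=\zeta/2$, and
\begin{align*}
Q_{1,+}f_2\big|_{w=0}&=\frac{h_1\zeta^2}4\Big(\frac{df_2}{dw}(0)+\frac{f_2(0)}{3\zeta}\Big),\\
Q_{2,-}f_2\big|_{w=0}&=-\frac{h_2\zeta^2}4\Big(\frac{df_2}{dw}(0)+\frac{f_2(0)}{3\zeta}\Big).
\end{align*}
Hence $g_2=p_2^{-1}Q_{2,-}f_2$ is entire. This is where the two copies fit together.

Now let
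$$
f_3=n_2^2F_2f_2=z_2^{-2}n_2^2\big(Q_{2,+}(g_2/n_2)-\zeta^3n_2f_2\big).
$$
By Lemma \ref{local} once more, $f_3$ and $g_3=n_2^{-1}Q_{2,+}f_3$ are entire. Finally,
$$
Pf=E_2f_3=z_2^{-2}\big(Q_{2,-}g_3-\zeta^3n_2p_2f_3\big)
$$
is entire.
\end{proof}

So far the values of $\kappa$ and $b$ have played no role. They are chosen for the sake of the next proposition.

\begin{proposition}\label{ellipticity}
The polynomial $\sigma_P$ is elliptic.
\end{proposition}

\begin{proof}
At a real point $\xi$ we have $a=w$, $a^*=\bar w$, where $w=\xi_1+i\xi_2$, and $\zeta=\xi_3$. Since $\bar b=-b$, formula (\ref{copies}) gives
$$
\sigma_2(w,\zeta)=\overline{\sigma_1(-\bar w,\zeta)}.
$$
So it is enough to consider $\sigma_1$. We have $\sigma_1(w,0)=\kappa^{-2}|w|^4$, and by homogeneity only the case $\zeta=1$ remains.

Suppose that $\sigma_1(w,1)=0$. Then $z=z_1$ and $y=y_1$ satisfy
\begin{equation}\label{zero}
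z^2y^2+2y+2z+3=0,
\qquad
\bar z-\tfrac12+\kappa(y+4)-b=0.
\end{equation}
For $z\ne0$ the first equation gives $y=z^{-2}\big(-1\pm(1+z)\sqrt{1-2z}\,\big)$, and for $z=0$ it gives $y=-3/2$. Putting $s=1\pm\sqrt{1-2z}$ in the former case and $s=2$ in the latter, we get
$$
z=\tfrac12-\tfrac12(s-1)^2,\qquad y=-\frac{2(s+1)}{s^2},\qquad s\ne0.
$$
Let $\rho=|s|^2>0$. Multiplied by $-s^2$, the second equation in (\ref{zero}) becomes
\begin{equation}\label{quadratic}
\alpha_2s^2+\alpha_1s+\alpha_0=0,
\end{equation}
where
$$
\alpha_2=\tfrac12-4\kappa+b=\frac{1-3i}{10},\qquad
\alpha_1=2\kappa-\rho,\qquad
\alpha_0=\tfrac12\rho^2+2\kappa.
$$
The conjugate of (\ref{quadratic}), multiplied by $s^2$, reads $\bar\alpha_0s^2+\rho\bar\alpha_1s+\rho^2\bar\alpha_2=0$. Eliminating $s^2$ we obtain $Ms+N=0$, where
\begin{align*}
N&=100\big(|\alpha_0|^2-\rho^2|\alpha_2|^2\big)=25\rho^4+10\rho^2+29,\\
M&=100\big(\bar\alpha_0\alpha_1-\rho\,\alpha_2\bar\alpha_1\big)\\
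&=-50\rho^3+20\rho^2-7\rho+29+i(61\rho-5\rho^2).
\end{align*}
Thus $N^2-\rho|M|^2=0$. However,
\begin{align*}
N^2-\rho|M|^2
&=625\rho^8-2500\rho^7+2500\rho^6-1125\rho^5+5340\rho^4\\
&\qquad-4930\rho^3+986\rho^2-841\rho+841\\
&=25\rho^2(5\rho^2-2)^2(\rho-2)^2+20\rho^2(5\rho^2-16\rho+9)^2\\
&\qquad+(\rho+1)(34\rho-29)^2+75\rho^5+320\rho^4\\
&\qquad+2\rho\,(37\rho^2-109\rho+145).
\end{align*}
This is positive for $\rho>0$, since $109^2<4\cdot37\cdot145$. We have reached a contradiction.
\end{proof}

\section{Main theorem}

It remains to put the two parts together.

\begin{theorem}\label{main}
Formula (\ref{P}) defines a scalar left-invariant differential operator $P$ on $G$, homogeneous of degree $16$. The operators $P$, $P^t$ and $P^*$ are analytic hypoelliptic. In particular, Rothschild's conjecture is false.
\end{theorem}

\begin{proof}
By Propositions \ref{criterion}, \ref{polynomial} and \ref{ellipticity}, we only have to show that $P_\lambda(\omega)$ is invertible for $\lambda=\pm1$ and $\omega\in\C^3$. We have
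$$
\sigma_P(\xi_1,\xi_2,0)=-|\kappa|^{-8}(\xi_1^2+\xi_2^2)^8.
$$
So $P_\lambda(\omega)$ is a relatively compact perturbation of $-|\kappa|^{-8}H^8$ and has index zero.

Let $A=d\pi_\lambda(a)$, so that $[A^*,A]=2\lambda$, and write
$$
P_\lambda(\omega)=\sum c_{jk}A^j(A^*)^k,
\qquad
L=\sum c_{jk}\,w^j\Big(2\lambda\frac d{dw}\Big)^k.
$$
The ordinary differential operator $L$ arises from $P$ by the substitution
$$
a=w+\omega_1+i\omega_2,\quad
a^*=2\lambda\frac d{dw}+\omega_1-i\omega_2,\quad
\zeta=\omega_3,\quad\mu=2\lambda.
$$
Under it each $z_j$ is an affine coordinate on $\C$, and $y_j=h_j\,d/dz_j+\mathrm{const}$ with $h_j\ne0$. By (\ref{P}) and Lemma \ref{monodromy}, neither $L$ nor its transpose $L^t$ annihilates a nonzero entire function.

We now use the Bargmann model, in which the smooth vectors are entire functions. If $\lambda=1$, then $A=w$ and $A^*=2\,d/dw$. Thus $P_1(\omega)=L$ is injective.

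If $\lambda=-1$, then $A^*=w$ and $A=2\,d/dw$, so
$$
P_{-1}(\omega)^*=\sum\bar c_{jk}\Big(2\frac d{dw}\Big)^kw^j.
$$
If this operator annihilates $f$, then $L^t$ annihilates $\overline{f(\bar w)}$, and hence $f=0$.

In both cases the vanishing of the index shows that $P_\lambda(\omega)$ is invertible.
\end{proof}

\section{Treves curves}

Let $\Sigma$ be the characteristic manifold of an operator. A nonconstant curve in $\Sigma$ is called a \emph{Treves curve} if its tangent vectors are symplectically orthogonal to $\Sigma$. Since \cite{treves} such curves have been regarded as the basic obstruction to analytic hypoellipticity. M\'etivier \cite{metivier2} confirmed this for a class of operators with nonsymplectic characteristic manifolds. Recall that an operator is \emph{transversally elliptic} if, locally on the cosphere bundle, the modulus of its principal symbol is comparable to a power of the distance to $\Sigma$.

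\begin{corollary}
There is a formally selfadjoint, nonnegative, transversally elliptic operator with polynomial coefficients on $\R^4$ which is analytic hypoelliptic and whose characteristic manifold is foliated by Treves curves.
\end{corollary}

\begin{proof}
Take $P^*P$, which is analytic hypoelliptic by Theorem \ref{main}. By (\ref{principal}) and Proposition \ref{ellipticity} its principal symbol vanishes exactly to order $32$ on
$$
\Sigma=\big\{\xi_1=\tfrac12x_2\tau,\ \ \xi_2=-\tfrac12x_1\tau,\ \ \xi_3=0,\ \ \tau\ne0\big\}.
$$
The field $\partial/\partial x_3$ is tangent to $\Sigma$. It is the Hamilton field of $\xi_3$, which vanishes on $\Sigma$, so it is also symplectically orthogonal to $\Sigma$.
\end{proof}

The sublaplacian of $G$ has the same characteristic manifold and is not analytic hypoelliptic. Our operator is not a sum of squares of real vector fields, so the corollary says nothing about the conjecture of Treves for that class (see \cite{abm}). We do not know the least order of an analytic hypoelliptic homogeneous operator on $G$, nor which other groups carry one.

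\end{document}
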